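\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{ass}[thm]{Assumption}
\newtheorem{rem}[thm]{Remark}

\newcommand{\PP}{\mathbb{P}}
\newcommand{\Aff}{\mathbb{A}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\e}{\mathbf{e}}
\newcommand{\so}{\mathfrak{so}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\Hpar}{H^1_{\rm par}}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\pardeg}{pardeg}
\DeclareMathOperator{\MC}{MC}
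\renewcommand{\theenumi}{\roman{enumi}}

\begin{document}

\title{On motives over Shimura varieties of mixed type $D_n$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We construct Hodge generic subvarieties of dimension $n-3$ in infinitely many Shimura varieties of mixed type $D_n$, which are not of abelian type, over which the adjoint variation of Hodge structure comes from a smooth projective family.
\end{abstract}

\maketitle

\section*{Introduction}

According to Deligne \cite{De79}, a Shimura variety with rational weight should parametrize motives. For the varieties of abelian type, such motives are supplied by abelian varieties, cf.~\cite{Mi}. This leaves out the types $E_6$ and $E_7$, some forms of $D_4$, and one classical series. The latter consists of the varieties of \emph{mixed type} $D_n$, $n\geq 5$, whose group has both $\so(2,2n-2)$ and $\so^*(2n)$ among its real factors. The first factor calls for the Kuga--Satake construction and the second for the standard representation, and no abelian variety serves both.

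The purpose of this article is to show that Shimura varieties of mixed type can nevertheless have Hodge generic points, and positive dimensional families of such points, whose Hodge structures occur in the cohomology of smooth projective varieties. We know of no earlier example of such a point. The closest constructions are those of motives from rigid local systems, by Dettweiler and Reiter \cite{DR10} for $G_2$, by Yun \cite{Yu} for $E_7$ and $E_8$, and by F{\ae}rgeman \cite{Fa} for rigid $G$-local systems in general. They do not address the point which matters here: the Hodge types of \emph{all} Galois conjugates have to be of Hermitian symmetric type at the same time.

In Section~\ref{secpull} we pull back a rank two local system with three singular points along the $j$-maps of certain elliptic K3 surfaces. The middle convolution of the result with the quadratic Kummer sheaf is an orthogonal local system $V$ of rank $2n$.

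In Section~\ref{sechodge} we show that, for suitable local monodromy, each Galois conjugate of $V$ has Hodge numbers $(1,2n-2,1)$ or $(n,n)$ (Proposition~\ref{prophodge}). The tool is the Riemann--Roch formula for parabolic cohomology of Dettweiler and Sabbah \cite{DS}, in the form given by Dettweiler and Reiter \cite{DR20}. The Hodge numbers of all conjugates of a convolution of a rank two system were used before by Lam, Landesman and Litt \cite{LLL}, in order to prove finiteness of monodromy. We also bound the rank of the period map (Proposition~\ref{proprank}). This is done by moving the branch points of the $j$-map, a method applied to elliptic surfaces by Shepherd-Barron \cite{SB}.

In Section~\ref{secmon} the connected monodromy group of $V$ is shown to be ${\rm SO}_{2n}$ (Theorem~\ref{thmmon}). The proof combines Katz' irreducibility theorem \cite{Ka} with an argument in the spirit of Zarhin \cite{Za}.

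The main result is Theorem~\ref{thmmain} in Section~\ref{secshim}. It gives a Shimura variety of mixed type $D_n$ attached to the field $\QQ(\cos 2\pi/N)$, and a Hodge generic subvariety of dimension $n-3$ over which the adjoint variation is geometric, whenever
\[
5\leq n\leq 8,\ N\geq 7\qquad\text{or}\qquad 5\leq n\leq 17,\ N\in\{14,18,22\}.
\]
Hence the Hodge generic points of geometric origin are dense in these Shimura varieties (Corollary~\ref{cordense}). This falls short of Deligne's full expectation: we do not obtain a family over the whole Shimura variety, and we do not treat $n>17$.

\section{Preliminary results}\label{secprel}

All varieties are complex and quasi-projective. We put $\e(a)=\exp(2\pi i a)$. A \emph{variation} is a polarizable complex variation of Hodge structure on a smooth connected variety. By \cite{De87}, 1.12 and 1.13, the local system underlying a variation is semisimple. Each irreducible summand $V$ carries a variation, unique up to a shift of the Hodge filtration, and the corresponding isotypic component is the tensor product of this variation with a constant Hodge structure. So the list of Hodge numbers of $V$ depends only on the local system. For $\sigma\in\Aut(\CC)$, the \emph{Galois conjugate} $V^\sigma$ is obtained by applying $\sigma$ to the monodromy matrices.

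\begin{defn}
A complex local system is \emph{of geometric origin} if, over a dense open subset, it is a direct summand of $\bigoplus_kR^k\pi_*\CC$ for a smooth projective morphism $\pi$.
\end{defn}

This class contains the local systems with finite monodromy. It is stable under Galois conjugation, tensor products and dominant pull-backs. It is also stable under taking the parabolic cohomology
\[
\Hpar(L)=H^1(\PP^1,j_*L)\qquad (j:\PP^1\setminus D\hookrightarrow \PP^1)
\]
in a family of punctured lines. This last fact follows from the Leray spectral sequence, the weight filtration and the semisimplicity theorem of \cite{De71}.

Let $L$ be a variation on $\PP^1\setminus D$ whose local monodromies have finite order. Let $\overline L$ be the Deligne extension whose residues have eigenvalues in $[0,1)$, and set
\[
h^p(L)=\rk \gr_F^p\overline L,\qquad \delta^p(L)=\deg\gr^p_F\overline L.
\]
We recall the asymptotic behaviour of the Hodge metric, cf.~\cite{SS}. Near a point of $D$ with coordinate $u$, the norm of a nonzero multivalued flat section is bounded above and below. If $\gr^p_F\overline L$ is a line bundle with residue $r$ at this point, then a local generator has norm comparable to $|u|^r$. The Higgs field is bounded with respect to the Poincar\'e metric. The \emph{parabolic degree} $\pardeg \gr^p_FL$, that is, $\delta^p(L)$ plus the sum of the residues on $\gr^p_F\overline L$, is the integral of the Chern form of the Hodge metric. Hence it is multiplied by the degree under a finite pull-back, and it is not changed by a twist of finite order. If $L$ is irreducible with $h^0=h^1=1$, then
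\[
\pardeg\gr^1_FL=-\pardeg\gr^0_FL>0.
\]

The space $\Hpar(L)$ has a Hodge structure \cite{Zu}, and in families these Hodge structures form a variation \cite{Sa}. The following is \cite{DS}, Proposition~2.3.3, as reformulated in \cite{DR20}, Section~1, in the case where there are no local invariants.

\begin{prop}\label{propRR}
Assume that $L$ is irreducible and that no local monodromy at a point of $D\neq\emptyset$ has the eigenvalue $1$. Then
\[
h^p(\Hpar(L))=\delta^{p-1}(L)-\delta^p(L)-h^p(L)+(|D|-1)\,h^{p-1}(L).
\]
\end{prop}

If moreover $F^2L=0$, then by \cite{Zu}
\begin{equation}\label{eqtop}
F^2\Hpar(L)=H^0\big(\PP^1,F^1\overline L\otimes\Omega^1(\log D)\big).
\end{equation}

For a nonzero rational function $g$ we write $K(g)$ for the rank one local system generated by $\sqrt g$. We need the following special case of Katz' results on the middle convolution, cf.~\cite{Ka}, Sections~2.9 and~3.3, and \cite{DR00}.

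\begin{prop}\label{propkatz}
Let $L$ be an irreducible local system of rank two on $\Aff^1_z\setminus\{p_1,\ldots,p_m\}$. Assume that its monodromy at $\infty$ is $-1$ and that its monodromy $A_i$ at $p_i$ does not have the eigenvalue $1$. Then the local system $\MC_{-1}(L)$ on $\Aff^1_t\setminus\{p_1,\ldots,p_m\}$ with fibres $\Hpar(L\otimes K(z-t))$ is irreducible of rank $2m-2$. Its monodromy $T_i$ at $p_i$ satisfies $\rk(T_i-1)=2$, and the map induced by $T_i$ modulo $\ker(T_i-1)$ is conjugate to $-A_i$.
\end{prop}

Let $(G,X)$ be a Shimura datum with $G$ adjoint and $\QQ$-simple, so that $G=\Res_{F/\QQ}G_0$ with $F$ totally real and $G_0$ absolutely simple. Let $X^+$ be a component of $X$ and let $\Gamma\subset G(\QQ)$ be a torsion free arithmetic subgroup preserving $X^+$. The Lie algebra of $G$ defines a rational variation of Hodge structure of type $\{(-1,1),(0,0),(1,-1)\}$ on $\Gamma\backslash X^+$, the \emph{adjoint variation}. A point is \emph{Hodge generic} if its Mumford--Tate group is $G$, and a subvariety is Hodge generic if it contains such a point.

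\begin{defn}
The datum $(G,X)$ is of \emph{mixed type} $D_n$, where $n\geq5$, if the Lie algebra of $G_0$ is $\so(2,2n-2)$ at some real place of $F$ and $\so^*(2n)$ at some other real place.
\end{defn}

Such a datum is not of abelian type. That is, it is not a factor of the adjoint of a datum of Hodge type (\cite{De79}, Section~2.3, and \cite{Mi}, Section~10).

Finally, let $H=R^k\pi_*\QQ$ for a smooth projective morphism $\pi$. Let $\fm\subset\End(H)$ be the local system formed by the Lie algebras of the algebraic monodromy groups. By \cite{De71} and \cite{An}, it is a subvariation of semisimple Lie algebras. In particular, for an irreducible local system $V$ of geometric origin, the Lie algebra of the algebraic monodromy group is semisimple and is a subvariation of $\End(V)$.

\section{Pull-backs of triangle local systems}\label{secpull}

Let $\zeta\neq\pm1$ be a root of unity whose order is not $12$. Up to isomorphism, there is a unique local system $W_\zeta$ of rank two on $\PP^1_y\setminus\{0,1,\infty\}$ whose local monodromies have the eigenvalues
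\[
\e(\pm 1/6)\ \text{ at } 0,\qquad \e(\pm1/4)\ \text{ at }1,\qquad \zeta^{\pm1}\ \text{ at }\infty.
\]
It has trivial determinant, and it is irreducible because $\zeta\neq\e(\pm\frac16\pm\frac14)$. It is a twist of a Gauss hypergeometric system with rational parameters, so Euler's integral shows that it is of geometric origin. By uniqueness,
\begin{equation}\label{eqW}
W_\zeta^\sigma\simeq W_{\sigma(\zeta)},\qquad W_{\zeta^{-1}}\simeq W_\zeta,\qquad W_{-\zeta}\simeq W_\zeta\otimes K(y-1).
\end{equation}

\begin{lemma}\label{lemW}
Let $\zeta=\e(\pm a)$ with $0<a<1/2$.
\begin{enumerate}
\item If $1/12<a<5/12$, then $W_\zeta$ is unitary.
\item If $a<1/12$, then $W_\zeta$ carries a variation with $h^0=h^1=1$. The residue on $\gr^1_F$ at $\infty$ is $1-a$, and $\pardeg\gr^1_FW_\zeta=1/12-a$.
\end{enumerate}
\end{lemma}

\begin{proof}
The products of two elements of ${\rm SU}(2)$ with eigenvalues $\e(\pm\frac16)$ and $\e(\pm\frac14)$ have the eigenvalues $\e(\pm b)$, where $b$ runs through $[\frac14-\frac16,\frac14+\frac16]$. So $W_\zeta$ is unitary exactly in case~(i).

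In case~(ii) the variation therefore has two Hodge bundles, say $\gr^1_F$ and $\gr^0_F$, and a nonzero Higgs field
\[
\theta:\gr^1_F\overline W_\zeta\longrightarrow \gr^0_F\overline W_\zeta\otimes\Omega^1(\log\{0,1,\infty\}).
\]
For $y\in\{0,1,\infty\}$, let $r_y$ be the residue on $\gr^1_F$. The residue on $\gr^0_F$ is then $1-r_y$. Put $o_y={\rm ord}_y(\theta)+1-2r_y$. The size of $\theta$ near $y$ is comparable to $|u|^{o_y}|du/u|$, hence $o_y>0$. Let $d=\pardeg\gr^1_FW_\zeta>0$ and let $\nu\geq0$ be the number of the other zeros of $\theta$. Comparing degrees gives
\[
o_0+o_1+o_\infty+\nu=1-2d<1.
\]
Modulo $\ZZ$ one has $o_0\equiv\pm\frac13$, $o_1\equiv\frac12$ and $o_\infty\equiv\pm2a$. As $2a<\frac16$, the only possibility is $(o_0,o_1,o_\infty,\nu)=(\frac13,\frac12,2a,0)$. Thus $d=\frac1{12}-a$. Finally, $r_\infty\in\{a,1-a\}$ and $-2r_\infty\equiv2a$ imply $r_\infty=1-a$.
\end{proof}

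\begin{lemma}\label{lemcover}
Let $(e_1,\ldots,e_m)$ be a partition of $18$ which refines $(6,6,2,2,2)$. There is a rational function $\varphi(z)$ of degree $18$ with the following properties:
\begin{enumerate}
\item $\varphi$ has six triple zeros and $\varphi-1$ has nine double zeros;
\item the poles $p_1,\ldots,p_m$ of $\varphi$ have the orders $e_1,\ldots,e_m$;
\item there are exactly $m-5$ further critical points. They are simple, and their critical values $\lambda_1,\ldots,\lambda_{m-5}\in\CC\setminus\{0,1\}$ are distinct.
\end{enumerate}
\end{lemma}

\begin{proof}
For $m=5$ take the $j$-invariant of the Legendre curve with parameter $z^3$,
\[
\varphi(z)=\frac{4\,(z^6-z^3+1)^3}{27\,z^6(z^3-1)^2}.
\]
Suppose that $\varphi$ is given, and order its branch cycles so that the one over $\infty$, say $s$, comes last. For a suitable transposition $\tau$, the permutation $s\tau$ arises from $s$ by cutting a given cycle into two cycles of given lengths. Replace $s$ by the pair $s\tau,\tau$. This preserves the product relation, the transitivity and, by the Riemann--Hurwitz formula, the genus. The claim follows by induction from Riemann's existence theorem.
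\end{proof}

From now on we work in the following situation.

\begin{ass}\label{ass}
\begin{enumerate}
\item We fix a partition $(e_1,\ldots,e_m)$ which refines $(6,6,2,2,2)$, and we assume that $n:=m-1$ is at least $5$.
\item The root of unity $\zeta$ has order greater than $12$, and $\zeta^{e_i}\neq1$ for all $i$. Note that this condition is invariant under $\Aut(\CC)$.
\item Consider the pairs $(\varphi,t)$, where $\varphi$ is as in Lemma~\ref{lemcover} with $\varphi(\infty)\notin\{0,1,\infty\}$, and where $t\in\Aff^1$ is such that $\lambda_0:=\varphi(t)$ differs from $0,1,\infty,\lambda_1,\ldots,\lambda_{m-5}$. We let $S$ be a component of the variety of these pairs.
\end{enumerate}
\end{ass}

The variety $S$ is smooth. Locally, it is the product of an open subset of ${\rm PGL}_2(\CC)$, which acts on the coordinate $z$, and a polydisc of dimension $n-3$ with coordinates $\lambda_0,\ldots,\lambda_{m-5}$.

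Let $P_\varphi$ be the monic polynomial of degree $15$ whose roots are the points of $\varphi^{-1}\{0,1\}$. The monodromy of $\varphi^*W_\zeta$ at each of these points is $-1$. Hence
\[
L_{\varphi,t}:=\varphi^*W_\zeta\otimes K\big(P_\varphi(z)(z-t)\big)
\]
extends to a local system on $\PP^1\setminus D$, where $D=\{p_1,\ldots,p_m,t\}$. It has trivial determinant. Its monodromy has the eigenvalues $\zeta^{\pm e_i}$ at $p_i$ and is equal to $-1$ at $t$.

\begin{defn}
Let $V_\zeta$ be the local system on $S$ with fibres $\Hpar(L_{\varphi,t})$.
\end{defn}

\begin{lemma}\label{lemV}
\begin{enumerate}
\item The local system $V_\zeta$ is of geometric origin and has a flat nondegenerate symmetric form. Moreover, $V_\zeta^\sigma\simeq V_{\sigma(\zeta)}$ and $V_{\zeta^{-1}}\simeq V_\zeta$.
\item The local systems $L_{\varphi,t}$ are irreducible, and $V_\zeta$ has rank $2n$. Its monodromy group contains elements $T_1,\ldots,T_m$ with $\rk(T_i-1)=2$ which generate an irreducible subgroup. The eigenvalues of $T_i$ are $-\zeta^{e_i},-\zeta^{-e_i},1,\ldots,1$.
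\item Let all $e_i$ be even. Then replacing $\zeta$ by $-\zeta$ does not change $L_{\varphi,t}$, and it changes $V_\zeta$ by a twist of order at most two.
\end{enumerate}
\end{lemma}

\begin{proof}
The alternating form on $L_{\varphi,t}$ and the cup product define a symmetric form on parabolic cohomology, which is nondegenerate by Poincar\'e duality. The rest of~(i) follows from \eqref{eqW} and Section~\ref{secprel}.

In~(ii) we may replace $\zeta$ by a Galois conjugate and assume that $\zeta=\e(a)$ with $0<a<1/12$. Then $\varphi^*W_\zeta$ is a variation of rank two with nonzero Higgs field, so it is irreducible. For fixed $\varphi$, the restriction of $V_\zeta$ to the $t$-line agrees, on a dense open subset, with $\MC_{-1}(\varphi^*W_\zeta\otimes K(P_\varphi))$. Now apply Proposition~\ref{propkatz}.

If all $e_i$ are even, then $K(\varphi-1)$ is unramified on each fibre of $S\times\PP^1\to S$, so it comes from $S$. Together with \eqref{eqW} this gives~(iii).
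\end{proof}

\begin{rem}
In the excluded case $\zeta=1$, the role of $W_\zeta$ is played by the cohomology of a family of elliptic curves over the $j$-line. Then $L_{\varphi,t}$ belongs to the elliptic K3 surface with $j$-map $\varphi$ and singular fibres $I_{e_1},\ldots,I_{e_m},I_0^*$. The choice of the degree $18=24-6$ is what makes the extreme Hodge numbers in the next proposition equal to one.
\end{rem}

\section{Hodge data of the convolution}\label{sechodge}

\begin{prop}\label{prophodge}
Let $\zeta=\e(\pm a)$ with $0<a<1/2$. The Hodge numbers of $V_\zeta$ are
\begin{enumerate}
\item $(1,2n-2,1)$ if $a<1/12$;
\item $(n,n)$ if $1/12<a<5/12$;
\item $(1,2n-2,1)$ if $a>5/12$ and all $e_i$ are even.
\end{enumerate}
\end{prop}

\begin{proof}
Write $L=L_{\varphi,t}$. At each of the $m+1$ points of $D$, the two residues are nonzero and add up to $1$. Therefore
\begin{equation}\label{eqtotal}
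\sum_p\delta^p(L)=-(m+1).
\end{equation}

Let $a<1/12$. By Lemma~\ref{lemW}(ii), the parabolic degree of $\gr^1_FL$ is $18(\frac1{12}-a)$. Since $0<e_ia<1$, its residue at $p_i$ is $1-e_ia$. Its residue at $t$ is $\frac12$. Using $\sum e_i=18$ we find
\begin{equation}\label{eqdelta}
\delta^1(L)=18\Big(\frac1{12}-a\Big)-\sum_{i=1}^m(1-e_ia)-\frac12=1-m,
\end{equation}
and $\delta^0(L)=-2$ by \eqref{eqtotal}. Proposition~\ref{propRR} gives
\begin{align*}
h^2(\Hpar(L))&=\delta^1(L)+m=1,\\
h^1(\Hpar(L))&=\delta^0(L)-\delta^1(L)-1+m=2m-4,\\
h^0(\Hpar(L))&=-\delta^0(L)-1=1.
\end{align*}
This proves~(i). By Lemma~\ref{lemV}(iii), the same computation with $\frac12-a$ in place of $a$ proves~(iii).

In case~(ii) the local system $L$ is unitary, so we may take $h^0(L)=2$ and $\delta^0(L)=-(m+1)$. Then
\[
h^1(\Hpar(L))=-(m+1)+2m=n,\qquad h^0(\Hpar(L))=(m+1)-2=n.\qedhere
\]
\end{proof}

\begin{prop}\label{proprank}
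Let $\zeta=\e(a)$ with $0<a<1/12$. Let $\Delta\subset S$ be a small polydisc on which $\lambda_0,\ldots,\lambda_{m-5}$ are coordinates, and trivialize $V_\zeta$ over $\Delta$. Then the map which sends a point of $\Delta$ to the line $F^2\Hpar(L_{\varphi,t})$ is an immersion.
\end{prop}

\begin{proof}
Write $W=W_\zeta$ and $L=L_{\varphi,t}$. By \eqref{eqdelta}, the line bundle $F^1\overline L\otimes\Omega^1(\log D)$ has degree $0$. Choose a nowhere vanishing section $\omega$ of it which depends holomorphically on the point of $\Delta$. By \eqref{eqtop}, its class spans $F^2\Hpar(L)$.

Let $C$ be the smooth projective curve $w^2=P_\varphi(z)(z-t)$ and let $f:C\to\PP^1_y$ be the map given by $\varphi$. Put $C^\circ=C\setminus f^{-1}\{0,1,\infty\}$, and let $R\subset C^\circ$ be the set of ramification points of $f$. These are simple and lie over $\lambda_0,\ldots,\lambda_{m-5}$, with at least one over each $\lambda_j$.

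We regard $\omega$ as a holomorphic one-form on $C^\circ$ with values in $f^*F^1W$. It does not vanish on $R$. For the points over $\lambda_j$ with $j\geq1$ this is clear. For the point over $t$ it holds because the residue of $L$ at $t$ is $\frac12$. Near a puncture of $C^\circ$ with coordinate $u$, use a multivalued flat frame of eigenvectors of the local monodromy. In this frame, each coefficient of $\omega$ has the form
\begin{equation}\label{eqpunct}
u^r\cdot(\text{holomorphic})\cdot\frac{du}{u},\qquad r>0.
\end{equation}

Let $\partial_j$ denote the derivative with respect to $\lambda_j$ at constant $y$. The form $\partial_j\omega$ represents the Gauss--Manin derivative of the class of $\omega$ in $H^1(C^\circ\setminus R,f^*W)$. It has values in $f^*F^1W$, because $F^1W$ depends on $y$ only. It still satisfies \eqref{eqpunct}, because the family of covers is constant near $y=0,1,\infty$.

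Near a point of $R$ over $\lambda_j$, write $y=\lambda_j+u^2$ and $\omega=\alpha\,du$. Here $\alpha$ is a section of $f^*F^1W$ which does not vanish at $u=0$. The forms $\partial_k\omega$ with $k\neq j$ are holomorphic at this point, whereas $\partial_ju=-1/(2u)$ gives
\begin{equation}\label{eqpole}
\partial_j\omega=-\nabla\Big(\frac{\alpha}{2u}\Big)+\text{holomorphic}.
\end{equation}

Suppose now that the tangent vector $\sum c_j\,\partial/\partial\lambda_j$ is in the kernel of the differential of our map. Then, for some $c\in\CC$,
\[
\sum_jc_j\,\partial_j\omega-c\,\omega=\nabla g
\]
with a holomorphic section $g$ of $f^*W$ over $C^\circ\setminus R$. Integrating \eqref{eqpunct} shows that $g$ has bounded Hodge norm at the punctures. By \eqref{eqpole}, the section $g+c_j\alpha/(2u)$ is holomorphic at each point of $R$ over $\lambda_j$. Since $\alpha$ lies in $f^*F^1W$, the image of $g$ in $f^*\gr^0_FW$ is a bounded holomorphic section over all of $C^\circ$. This line bundle has negative parabolic degree, so the image is zero.

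Thus both $g$ and $\nabla g$ have values in $f^*F^1W$. In other words, $g$ is killed by the Higgs field, which is a nonzero map of line bundles. It follows that $g=0$, and hence $c_j=0$ for all $j$.
\end{proof}

\section{Monodromy of the convolution}\label{secmon}

\begin{thm}\label{thmmon}
The algebraic monodromy group of $V_\zeta$ has the Lie algebra $\so_{2n}$.
\end{thm}

\begin{proof}
The claim is invariant under Galois conjugation, so we may assume that the Hodge numbers are $(1,2n-2,1)$. Let $V$ be a fibre of $V_\zeta$, let $\Pi\subset{\rm O}(V)$ be the monodromy group and let $\mathfrak{l}\subset\so(V)$ be the Lie algebra of its Zariski closure. Write the Hodge decomposition as
\[
V=V^1\oplus V^0\oplus V^{-1},\qquad \dim V^{\pm1}=1,
\]
and let $h$ act on $V^p$ by multiplication with $p$. By the uniqueness of the variation, the symmetric form pairs $V^p$ with $V^{-p}$, so $h\in\so(V)$. By Section~\ref{secprel}, the Lie algebra $\mathfrak l$ is semisimple and normalized by $h$.

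Let $\fa$ be the sum of those simple ideals of $\mathfrak l$ on which ${\rm ad}\,h$ is nonzero. The eigenvalues of ${\rm ad}\,h$ on a simple ideal are locally constant on $S$, hence $\fa$ is normalized by $\Pi$. If $\fa$ were zero, then a subgroup of finite index in $\Pi$ would commute with $h$ and thus preserve the Hodge metric on $V$. Then $V_\zeta$ would be unitary and would have only one Hodge number. So $\fa\neq0$. As $\Pi$ is irreducible, $\fa$ has no nonzero invariant vector in $V$.

The derivation ${\rm ad}\,h$ of $\fa$ is inner. Hence $h$ is the sum of an element of $\fa$ and a semisimple endomorphism which commutes with $\fa$. We can therefore decompose $V$ into irreducible $\fa$-modules which are stable under $h$. None of them is a trivial module, so by the definition of $\fa$ the endomorphism $h$ is scalar on none of them. Each summand thus contains $V^1$ or $V^{-1}$, and there are at most two summands.

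Suppose that there are two. As $\Pi$ is irreducible and normalizes $\fa$, both have dimension $n$. We use the elements $T_i$ of Lemma~\ref{lemV}(ii).

If the two summands are not isomorphic, then each $T_i$ preserves or exchanges them. An exchange would give $\rk(T_i-1)\geq n>2$. So all $T_i$ preserve both summands.

If they are isomorphic, then $V=M\otimes\CC^2$ with $M$ irreducible under $\fa$, and $T_i=A_i\otimes B_i$. If some $B_i$ is not scalar, choose $v\in\CC^2$ with $B_iv\notin\CC v$. Then $T_i-1$ is injective on $M\otimes v$, which again gives $\rk(T_i-1)\geq n$. So all $B_i$ are scalar, and all $T_i$ preserve $M\otimes v$ for every $v$.

In both cases the $T_i$ generate a reducible group, a contradiction. Hence $V$ is irreducible under $\fa$.

The element $h$ grades $\so(V)$, and with it $\fa$, in the degrees $-1,0,1$. The line $V^1$ generates $V$ and is stable under $\fa^0\oplus\fa^1$, so $V^0=\fa^{-1}V^1$. Therefore
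\[
\dim\fa^{-1}\geq 2n-2=\dim\so(V)^{-1}.
\]
Thus $\fa^{-1}=\so(V)^{-1}$, and in the same way $\fa^1=\so(V)^1$. These two subspaces generate a nonzero ideal of the simple Lie algebra $\so(V)$. So $\fa=\mathfrak l=\so(V)$.
\end{proof}

\section{Subvarieties of Shimura varieties of mixed type}\label{secshim}

For $N\geq7$ let $F_N=\QQ(\cos2\pi/N)$. We label its real places by the integers $k$ prime to $N$ with $0<k<N/2$, the place $k$ sending $\cos2\pi/N$ to $\cos2\pi k/N$.

\begin{thm}\label{thmmain}
Let $n,N$ and $c$ be as in one of the following cases:
\begin{itemize}
\item[(a)] $5\leq n\leq 8$, $N\geq7$ and $c=1/6$;
\item[(b)] $5\leq n\leq 17$, $N\in\{14,18,22\}$ and $c=1/12$.
\end{itemize}
Then there is a Shimura datum $(G,X)$ with $G=\Res_{F_N/\QQ}G_0$ adjoint, such that the following holds.
\begin{enumerate}
\item The Lie algebra of $G_0$ at the place $k$ is $\so(2,2n-2)$ if $k/N<c$, and $\so^*(2n)$ otherwise. The datum is of mixed type $D_n$, hence not of abelian type.
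\item There are a torsion free arithmetic subgroup $\Gamma\subset G(\QQ)$, a smooth connected variety $S'$ and a morphism $\Phi:S'\to\Gamma\backslash X^+$ whose image has dimension $n-3$ and whose monodromy is Zariski dense in $G$. The image is Hodge generic.
\item There are a smooth projective morphism $\rho:\mathcal Y\to S'$ and an integer $q$ such that the pull-back under $\Phi$ of the adjoint variation is a direct summand of the rational variation of Hodge structure $R^{2q}\rho_*\QQ(q)$.
\end{enumerate}
\end{thm}

\begin{proof}
We first choose the data of Assumption~\ref{ass}.

In case~(a), take a refinement of $(6,6,2,2,2)$ into $n+1$ even parts with $e_1=2$, and put $\zeta=\e(1/2N)$. Since $e_i\leq6<2N$, the assumption is satisfied. Let $\sigma\in\Aut(\CC)$ induce the place $k$, and write $\sigma(\zeta)=\e(\pm a)$ with $0<a<1/2$. Then $k/N$ is equal to $2a$ or to $1-2a$. So $k/N<1/6$ if and only if $a<1/12$ or $a>5/12$.

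In case~(b), take a refinement into $n+1$ parts with $e_1=1$, and put $\zeta=\e(1/N)$. Again the assumption is satisfied, and now $a=k/N$. The values of $k$ are $1,3,5$ for $N=14$, they are $1,5,7$ for $N=18$, and they are $1,3,5,7,9$ for $N=22$. Thus $a<1/12$ for $k=1$, and $1/12<a<5/12$ for all other $k$.

Put $V=V_\zeta$. In both cases, Proposition~\ref{prophodge} shows that
\begin{equation}\label{eqtypes}
V^\sigma\text{ has the Hodge numbers }
\begin{cases}(1,2n-2,1)&\text{if }k/N<c,\\ (n,n)&\text{otherwise.}\end{cases}
\end{equation}
The first line occurs for $k=1$. The second line occurs too. In case~(b) we have just seen this. In case~(a) take $k=(N-1)/2$ if $N$ is odd, $k=N/2-1$ if $4$ divides $N$, and $k=N/2-2$ otherwise.

Next we construct $G$. After shrinking $S$, the local system $V$ is a summand of $H_\CC$, where $H=R^q\pi_*\QQ$ for a smooth projective $\pi:\mathcal X\to S$. Let $\fm\subset\End(H)$ be as at the end of Section~\ref{secprel}. By Theorem~\ref{thmmon}, restriction to $V$ identifies one simple ideal of $\fm_\CC$ with $\so(V)$. An automorphism $\sigma$ of $\CC$ carries this ideal to the ideal $\so(V^\sigma)$. These identifications respect the Hodge structures, by the description of isotypic components in Section~\ref{secprel}. The sum of all the conjugate ideals is the complexification of a $\QQ$-simple ideal $\fg\subset\fm$, and $\fg$ is a rational subvariation of $\End(H)$. Let $G$ be the adjoint group of a fibre of $\fg$. Then $G=\Res_{F/\QQ}G_0$, where $G_0$ is absolutely simple of type $D_n$ and $F\subset\CC$ is the field of definition of the ideal $\so(V)$.

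We claim that $F=F_N$. If $\sigma$ fixes $F_N$, then $\sigma(\zeta)=\zeta^{\pm1}$, up to a sign in case~(a). By Lemma~\ref{lemV}, the local system $V^\sigma$ is then a twist of $V$ of finite order, so $\sigma$ fixes the ideal $\so(V)$. Hence $F\subset F_N$. Conversely, $F$ contains the traces of the monodromy on $\so(V)\simeq\Lambda^2V$. The eigenvalues of $T_1$ are $-\e(\pm1/N),1,\ldots,1$, so its trace on $\Lambda^2V$ is
\[
1+\binom{2n-2}{2}-(4n-4)\cos\frac{2\pi}{N}.
\]
This number generates $F_N$, and the claim follows.

The Hodge structure on the fibre of $\fg$ is compatible with the bracket, so it is given by a homomorphism from the Deligne torus to $G_\RR$. Let $X$ be its conjugacy class under $G(\RR)$. We check Deligne's axioms. By \eqref{eqtypes}, each $\so(V^\sigma)$ has exactly the three types $(-1,1),(0,0),(1,-1)$. In particular, the homomorphism is nontrivial on the $\QQ$-simple group $G$. The Weil operator induces a Cartan involution on the Lie algebra of the isometry group of a polarization of $H_\RR$. It preserves the semisimple subalgebra $\fg_\RR$, so it induces a Cartan involution there as well. Thus $(G,X)$ is a Shimura datum.

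The first line of \eqref{eqtypes} corresponds to the first node of the diagram $D_n$, that is, to the real form $\so(2,2n-2)$. The second line corresponds to one of the last two nodes, that is, to $\so^*(2n)$. This proves~(i).

The period map of $\fg$ is a holomorphic map from the universal cover of $S$ to a component $X^+$. The monodromy preserves a lattice in $\fg$. On a suitable finite \'etale cover $S'$ of $S$ it therefore lies in a torsion free arithmetic subgroup $\Gamma$ of $G(\QQ)$ which preserves $X^+$. We obtain a map $\Phi:S'\to\Gamma\backslash X^+$, which is algebraic by Borel's theorem \cite{Bo} and which pulls the adjoint variation back to $\fg$. Its monodromy is Zariski dense in $G$ by the definition of $\fm$. The connected monodromy group lies in the Mumford--Tate group of a very general point \cite{An}, so the image of $\Phi$ is Hodge generic.

The period map is locally constant along the orbits of ${\rm PGL}_2(\CC)$, so the image has dimension at most $n-3$. The Hodge filtration of $\so(V)$ determines the line $F^2V$, and $\zeta=\e(a)$ with $0<a<1/12$. So Proposition~\ref{proprank} gives equality, which proves~(ii).

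Finally, polarizable rational variations form a semisimple category. So $\fg$ is a direct summand of $\End(H)\simeq (H\otimes H)(q)$. By the K\"unneth formula, (iii) holds for the pull-back $\mathcal Y$ of $\mathcal X\times_S\mathcal X$ to $S'$.
\end{proof}

\begin{cor}\label{cordense}
Let $(G,X)$ be as in Theorem~\ref{thmmain}. Consider the Hodge generic points of $X$ whose adjoint Hodge structure is a direct summand of $H^{2q}(Y,\QQ(q))$ for a smooth projective variety $Y$. These points are dense in $X$ for the classical topology. None of their adjoint Hodge structures lies in the Tannakian category generated by the Hodge structures of abelian varieties.
\end{cor}

\begin{proof}
The set in question is nonempty by the theorem. It is stable under $G(\QQ)$, because translation by $G(\QQ)$ does not change the isomorphism class of the rational Hodge structure. By real approximation, $G(\QQ)$ is dense in $G(\RR)$, which gives the first claim.

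Suppose that the adjoint Hodge structure of a Hodge generic point lies in the category generated by $H^1(A,\QQ)$ for an abelian variety $A$. Then $G$ is a quotient of the Mumford--Tate group of $A$, compatibly with the Hodge structures. So $(G,X)$ is a factor of the adjoint of a datum of Hodge type, contrary to Theorem~\ref{thmmain}(i).
\end{proof}

\begin{rem}
The three values of $N$ in case~(b) correspond to the triangle groups $(2,3,7)$, $(2,3,9)$ and $(2,3,11)$, which are arithmetic \cite{Ta}. No arithmeticity is needed in case~(a). There the evenness of the pole orders makes the two non-unitary ranges $a<1/12$ and $a>5/12$ give the same Hodge numbers, and this is the reason why every $N\geq7$ is allowed.
\end{rem}

\begin{thebibliography}{DR20}

\bibitem[An]{An} Y.~Andr\'e, \emph{Mumford--Tate groups of mixed Hodge structures and the theorem of the fixed part}, Compositio Math. \textbf{82} (1992), 1--24.

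\bibitem[Bo]{Bo} A.~Borel, \emph{Some metric properties of arithmetic quotients of symmetric spaces and an extension theorem}, J. Differential Geom. \textbf{6} (1972), 543--560.

\bibitem[De71]{De71} P.~Deligne, \emph{Th\'eorie de Hodge II}, Publ. Math. IH\'ES \textbf{40} (1971), 5--57.

\bibitem[De79]{De79} P.~Deligne, \emph{Vari\'et\'es de Shimura: interpr\'etation modulaire, et techniques de construction de mod\`eles canoniques}, Proc. Sympos. Pure Math. \textbf{33}, Part~2, Amer. Math. Soc., 1979, 247--289.

\bibitem[De87]{De87} P.~Deligne, \emph{Un th\'eor\`eme de finitude pour la monodromie}, in: Discrete groups in geometry and analysis, Progr. Math. \textbf{67}, Birkh\"auser, 1987, 1--19.

\bibitem[DR00]{DR00} M.~Dettweiler and S.~Reiter, \emph{An algorithm of Katz and its application to the inverse Galois problem}, J. Symbolic Comput. \textbf{30} (2000), 761--798.

\bibitem[DR10]{DR10} M.~Dettweiler and S.~Reiter, \emph{Rigid local systems and motives of type $G_2$}, Compositio Math. \textbf{146} (2010), 929--963.

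\bibitem[DR20]{DR20} M.~Dettweiler and S.~Reiter, \emph{On the Hodge theory of the additive middle convolution}, Publ. Res. Inst. Math. Sci. \textbf{56} (2020).

\bibitem[DS]{DS} M.~Dettweiler and C.~Sabbah, \emph{Hodge theory of the middle convolution}, Publ. Res. Inst. Math. Sci. \textbf{49} (2013), 761--800.

\bibitem[Fa]{Fa} J.~F{\ae}rgeman, \emph{Motivic realization of rigid $G$-local systems on curves and tamely ramified geometric Langlands}, Selecta Math. (N.S.) \textbf{32} (2026), Paper No.~109.

\bibitem[Ka]{Ka} N.~M.~Katz, \emph{Rigid local systems}, Ann. of Math. Stud. \textbf{139}, Princeton Univ. Press, 1996.

\bibitem[LLL]{LLL} Y.~H.~J.~Lam, A.~Landesman and D.~Litt, \emph{Finite braid group orbits on ${\rm SL}_2$-character varieties}, arXiv:2308.01376.

\bibitem[Mi]{Mi} J.~S.~Milne, \emph{Shimura varieties and moduli}, in: Handbook of moduli, Vol.~II, International Press, 2013, 467--548.

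\bibitem[SS]{SS} C.~Sabbah and C.~Schnell, \emph{Degenerating complex variations of Hodge structure in dimension one}, arXiv:2206.08166.

\bibitem[Sa]{Sa} M.~Saito, \emph{Modules de Hodge polarisables}, Publ. Res. Inst. Math. Sci. \textbf{24} (1988), 849--995.

\bibitem[SB]{SB} N.~I.~Shepherd-Barron, \emph{Generic Torelli and local Schottky theorems for Jacobian elliptic surfaces}, Compositio Math. \textbf{159} (2023).

\bibitem[Ta]{Ta} K.~Takeuchi, \emph{Arithmetic triangle groups}, J. Math. Soc. Japan \textbf{29} (1977), 91--106.

\bibitem[Yu]{Yu} Z.~Yun, \emph{Motives with exceptional Galois groups and the inverse Galois problem}, Invent. Math. \textbf{196} (2014), 267--337.

\bibitem[Za]{Za} Yu.~G.~Zarhin, \emph{Hodge groups of K3 surfaces}, J. Reine Angew. Math. \textbf{341} (1983), 193--220.

\bibitem[Zu]{Zu} S.~Zucker, \emph{Hodge theory with degenerating coefficients: $L_2$ cohomology in the Poincar\'e metric}, Ann. of Math. \textbf{109} (1979), 415--476.

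\end{thebibliography}

\end{document}
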